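\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\ev}{\mathbf e}
\newcommand{\uu}{\underline u}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Prescribed curvature equations for all $p$]
{The Dirichlet problem for $p$-convex hypersurfaces of prescribed curvature, for all $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Dirichlet problem for graphs satisfying
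$\prod_{i_1<\dots<i_p}(\kappa_{i_1}+\dots+\kappa_{i_p})=f(X,\nu)$ for every $1\le p\le n$,
assuming that a subsolution exists. The boundary values are arbitrary, and the domain may be
any mean convex domain or belong to a larger class depending on $p$. Dong proved this for
$p\ge n/2$, zero boundary values and strictly convex domains. The main step is a global
curvature estimate for all symmetric hyperbolic polynomials whose cone contains the positive
orthant. It is obtained from a two-point maximum principle. In particular, the curvature
estimate for $\sigma_k(\kappa)=f(X,\nu)$ holds for every $k$.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$. We study hypersurfaces $M\subset\R^{n+1}$ whose principal curvatures $\kappa$,
position $X$ and unit normal $\nu$ satisfy
\begin{equation}\label{eq}
P(\kappa)=f(X,\nu)>0,\qquad \kappa\in\Gamma .
\end{equation}
The normal points upward on graphs and inward on closed hypersurfaces. Convex graphs and
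spheres have $\kappa_i\ge0$.

Throughout, $P$ is a \emph{G\aa rding operator}. By this we mean a symmetric homogeneous
polynomial of degree $m\ge1$ on $\R^n$ such that, with $\mathbf 1=(1,\dots,1)$, we have
$P(\mathbf 1)>0$, the polynomial $s\mapsto P(\lambda+s\mathbf 1)$ has only real roots for
each $\lambda\in\R^n$, and the component $\Gamma$ of $\{P>0\}$ containing $\mathbf 1$
contains $(0,\infty)^n$. A hypersurface, or a function of which it is the graph, is
\emph{admissible} if $\kappa\in\Gamma$. Our main example is
\[
\cM_p(\kappa)=\prod_{|I|=p}\kappa_I,\qquad \kappa_I=\sum_{i\in I}\kappa_i,\qquad
\Gamma=\cP_p=\{\kappa:\kappa_I>0\text{ whenever }|I|=p\}.
\]
Another is the elementary symmetric function $\sigma_k$, with
$\Gamma=\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}\subset\cP_{n-k+1}$.

\subsection*{Known results}
Dong \cite{D2} solved the Dirichlet problem for $\cM_p(\kappa)=f(X,\nu)$ for $p\ge n/2$, on
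strictly convex domains with zero boundary values, assuming that
$\partial f/\partial x_{n+1}\ge0$ and that a subsolution exists. The case $p=n-1$ is due to
Jiao and Sun \cite{JS}, and the cases $p=1,n$ are classical. Dong also treated all $p$ when
$f$ is independent of $\nu$, and asked about $1<p<n/2$ for general $f$. General boundary
values have been studied, for other operators or under other hypotheses, in
\cite{Iv,ILT,LC}.

For closed star-shaped hypersurfaces, the curvature estimate for $\cM_p$ is due to Chu and
Jiao \cite{CJ} for $p=n-1$ and to Dong \cite{D1} for $p\ge n/2$. Gong and Tu \cite{GoT} treat
special right-hand sides and record the general case $p<n/2$ as open.

For $\sigma_k$, the corresponding question was raised by Guan, Li and Li
\cite[Remark 3.5]{GLL}. It was answered for $k=2$ and for convex solutions by Guan, Ren and
Wang \cite{GRW}, and for $k=n-1,n-2$ by Ren and Wang \cite{RW1,RW2}. In 2026 Yan \cite{Yan}
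proved the estimate for $k\ge n/2$, and Yang \cite{Yang} independently proved it for $k>n/2$.

The last two papers rest on concavity inequalities for the third order terms, and Yan's
inequality requires a coefficient below $2k/n$. For $\cM_p$, Shi and Sui \cite{SS} proved an
inequality of this kind with the sharp coefficient $2/p$, and used it to solve the asymptotic
Plateau problem in hyperbolic space. When $k<n/2$ or $p>2$, these coefficients stay below the
value $1$ that the usual argument for general $f(X,\nu)$ calls for.

\subsection*{New results}
For a smooth bounded domain $\Omega\subset\R^n$, take the principal curvatures of
$\partial\Omega$ with the sign that is positive for balls. Consider the condition
\begin{equation}\label{Bp}\tag{$B_p$}
\text{the sum of the $p-1$ \emph{largest} principal curvatures of $\partial\Omega$ is
everywhere $\ge0$.}
\end{equation}
It is empty for $p=1$ and is mean convexity for $p=n$. Mean convex domains satisfy it for
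every $p$.

\begin{theorem}\label{A}
Let $1\le p\le n$, and let $P=\cM_p$ or $P=\sigma_{n-p+1}$. Let $\Omega$ be a smooth bounded
domain satisfying \eqref{Bp}, and let $\varphi\in C^\infty(\overline\Omega)$. Let
$f\in C^\infty(\overline\Omega\times\R\times\Sn)$ satisfy $f>0$ and
$\partial f/\partial x_{n+1}\ge0$. Suppose there is an admissible
$\uu\in C^2(\overline\Omega)$ with
\[
P(\kappa[\uu])\ge f(x,\uu,\nu[\uu])\ \text{ in }\Omega,\qquad
\uu=\varphi\ \text{ on }\partial\Omega .
\]
Then there is a unique admissible $u\in C^\infty(\overline\Omega)$ with
\[
P(\kappa[u])=f(x,u,\nu[u])\ \text{ in }\Omega,\qquad u=\varphi\ \text{ on }\partial\Omega .
\]
\end{theorem}

This answers Dong's question. It also removes his assumptions that $\Omega$ is strictly
convex and that $\varphi=0$. Example \ref{ex} shows that \eqref{Bp} cannot simply be omitted
when $p\ge2$.

\begin{theorem}\label{B}
Let $P$ be any G\aa rding operator and let $a>0$. Let $f$ be a positive $C^2$ function on
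$\{a\le|X|\le2/a\}\times\Sn$. Let $M$ be a closed $C^4$ radial graph over $\Sn$ satisfying
\eqref{eq}, with $|X|\le1/a$ and $-\ip X\nu\ge2a$. Then $|\kappa|\le C$, where $C$ depends
only on $P$, $a$, $\inf f$ and $\|f\|_{C^2}$.
\end{theorem}

Theorem \ref{B} covers $\cM_p$ for $1<p<n/2$ and $\sigma_k$ for $3\le k<n/2$. To our
knowledge both ranges were open.

\subsection*{Method}
We first prove a H\"older estimate for $\nu$. Once $\nu$ has a modulus of continuity, ordinary
concavity suffices to bound the curvature.

For the H\"older estimate we use the inscribed ball function of Andrews \cite{A} and
Andrews, Langford and McCoy \cite{ALM}, with one change. The ball is tangent to $M$, but it
is required to avoid only a copy of $M$ displaced by an amount $\eta$. We maximize a weighted
curvature of this ball over $\eta$ as well. Varying both contact points shows that the second
fundamental forms at the two points are comparable; this uses hyperbolicity. Varying $\eta$
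shows that one of them is nearly flat in a direction in which the other is not.

This argument is in the spirit of Ishii and Lions \cite{IL}. The weight $v-a$ below comes
from \cite{CNS}. The freedom to choose the variation of the second point is also exploited in
\cite{AL}. The boundary estimates adapt ideas of Ivochkina \cite{Iv}, Guan \cite{Gu} and
Trudinger \cite{T}, with a barrier built in the ambient space.

\section{Preliminaries}

\subsection{Algebra}
We regard $P$ as a polynomial on symmetric matrices, through their eigenvalues, and $\Gamma$
as a cone of matrices. We write $|A|$ for the operator norm. We use the following results of
G\aa rding \cite{Ga}; see also \cite{HL}. The cone $\Gamma$ is convex, $P=0$ on
$\partial\Gamma$, and $P^{1/m}$ is concave on $\Gamma$. For $A\in\Gamma$ and symmetric $B$,
\begin{equation}\label{roots}
P(B-sA)=P(A)\prod_{j=1}^m(s_j-s)\qquad\text{with all $s_j$ real}.
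\end{equation}
Moreover $B\in\Gamma$ if and only if all $s_j>0$, and $B\in\overline\Gamma$ if and only if
all $s_j\ge0$.

Let $A\in\Gamma$ have eigenvalues $\kappa_1\ge\dots\ge\kappa_n$, and let $F=F(A)$ be the
gradient of $\log P$ at $A$. In an eigenbasis of $A$ it is diagonal, with entries $F^i$. Put
\[
\cT=\sum_iF^i,\qquad \cS=\sum_iF^i\kappa_i^2 .
\]
Homogeneity, symmetry and concavity give
\begin{equation}\label{basic}
\sum_iF^i\kappa_i=m,\qquad F^1\le\dots\le F^n,\qquad
\tr(FB)\ge m\Big(\frac{P(B)}{P(A)}\Big)^{1/m}\quad(B\in\overline\Gamma).
\end{equation}
Taking $B=I$ shows that $\cT\ge c>0$ when $P(A)$ is bounded above. We use this freely.

Averaging over permutations shows that $\tr A>0$ on $\Gamma$. In \eqref{roots} we have
$\sum s_j=\tr(FB)$ and $\prod s_j=P(B)/P(A)$. For $B=e_i\otimes e_i$ this gives
$0\le s_j\le F^i$, so $F^iA-B\in\overline\Gamma$. Taking the trace gives $F^i\tr A\ge1$. Hence
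\begin{equation}\label{Slower}
F^i>0,\qquad |A|\le n\kappa_1\le n^2\cS .
\end{equation}
For $A,B\in\Gamma$ define
\[
\cD(A,B)=\tr(F(A)B)-m-\log\frac{P(B)}{P(A)}=\sum_j(s_j-1-\log s_j)\ge0 .
\]

\begin{lemma}\label{alg}
For each $C_1\ge1$ there are $\varepsilon_*,\mu_*>0$, depending only on $P$ and $C_1$, with
the following property. Let $\mu\ge\mu_*$, $A,B\in\Gamma$ and $\xi,\zeta\in\R^n$ satisfy
\begin{gather*}
P(A)\le C_1,\qquad \cD(A,B)\le C_1,\qquad |B|\le C_1\mu,\qquad
\tr\big(F(A)(A^2+B^2)\big)\le C_1\mu,\\
|\xi|\le C_1,\qquad|\zeta|\le C_1,\qquad A(\xi,\zeta)=\mu .
\end{gather*}
Then $B(\zeta,\zeta)>\varepsilon_*\mu$.
\end{lemma}

\begin{proof}
The bound on $\cD$ gives $s_j>c_0:=e^{-1-C_1}$ for all $j$, so $B-c_0A\in\Gamma$. By
\eqref{Slower}, $|A|\le n^2C_1\mu$. Put $\varepsilon_*=c_0/(2n^2C_1^3)$, and suppose the
conclusion fails along a sequence with $\mu\to\infty$. Pass to a subsequence along which
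$\xi$ and $\zeta$ converge, and
\[
A/\mu\to\hat A,\qquad B/\mu\to\hat B,\qquad F(A)/\cT\to G .
\]
Then $G\ge0$, $\tr G=1$, and $\tr(GH)\ge0$ for all $H\in\overline\Gamma$. Since $\cT\ge c$,
we have $\tr(G(\hat A^2+\hat B^2))=0$. Thus $G\hat A=G\hat B=0$.

We claim that $H\in\overline\Gamma$ and $GH=0$ imply $H\ge0$. Diagonalize $G$ and $H$
simultaneously and choose $j$ with $G_{jj}>0$, so that $H_{jj}=0$. If $H_{ii}<0$, then
$G_{ii}=0$. Interchanging the entries $H_{ii}$ and $H_{jj}$ gives $H'\in\overline\Gamma$ with
$\tr(GH')=G_{jj}H_{ii}<0$, which is impossible.

Applying the claim to $\hat A$ and to $\hat B-c_0\hat A$ gives $\hat B\ge c_0\hat A\ge0$. For
the limiting vectors, the Cauchy--Schwarz inequality now gives the contradiction
\[
1=\hat A(\xi,\zeta)^2\le\hat A(\xi,\xi)\,\hat A(\zeta,\zeta)
\le n^2C_1^3\,\varepsilon_*/c_0=\tfrac12 .\qedhere
\]
\end{proof}

\subsection{Geometry}
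Let $M$ satisfy \eqref{eq}, with second fundamental form $h$. At a given point we use an
orthonormal principal frame $e_i$, so that $\nabla_i\nu=-\kappa_ie_i$, and we evaluate
$F,\cT,\cS$ at $h$. A subscript $i$ on a vector denotes its component along $e_i$, and
$\top$ denotes tangential projection.

Let $\psi=\log f$. Let $\psi_X$ be its gradient in $X$, and let $b\in T_XM$ be its spherical
gradient in $\nu$. Define
\[
L=\sum_iF^i\nabla_{ii}+\sum_ib_i\nabla_i .
\]
Differentiating the equation gives $\sum_iF^ih_{iij}=\ip{\psi_X}{e_j}-\kappa_jb_j$. The
Codazzi equations give $\nabla_{ii}\nu=-\sum_jh_{iij}e_j-\kappa_i^2\nu$. Therefore
\begin{equation}\label{Lnu}
LX=m\nu+b,\qquad L\nu=-\cS\nu-\psi_X^\top .
\end{equation}

Let $\ev$ be the vertical unit vector. For graphs put $E(X)=\ev$ and $\iota=0$. For closed
star-shaped hypersurfaces put $E(X)=-X$ and $\iota=1$. In both cases $v=\ip E\nu$ is
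positive, and
\begin{equation}\label{Lv}
\nabla_iv=-\kappa_iE_i,\qquad Lv=-v\cS-\ip{\psi_X^\top}E+\iota m .
\end{equation}

\section{A H\"older estimate for the normal}

In this section and the next, $P$ is any G\aa rding operator, $f$ is positive and $C^2$, and
$M$ satisfies \eqref{eq}. We are in one of two cases.

\begin{itemize}
\item[(S)] $M$ is as in Theorem \ref{B}.
\item[(G)] $M$ is the graph of $u\in C^4(\Omega)\cap C^2(\overline\Omega)$ over the closure
of a smooth bounded domain, $\|u\|_{C^1}\le C_0$, and
\begin{equation}\label{bdry}
|D^2u(x_0)|\le C_0,\qquad |Du(x)-Du(x_0)|\le C_0|x-x_0|^{1/2}
\qquad(x_0\in\partial\Omega,\ x\in\overline\Omega).
\end{equation}
\end{itemize}
In case (G) we fix $a=a(C_0)>0$ with $v\ge2a$. Constants $C,c>0$ depend only on $P$, $a$,
$\inf f$ and $\|f\|_{C^2}$, and in case (G) also on $\Omega$ and $C_0$. In that case the
bounds on $f$ are taken over $|x_{n+1}|\le C_0$. We prove the following, which contains
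Theorem \ref{B}.

\begin{theorem}\label{global}
In both cases, $|\kappa|\le C$ on $M$.
\end{theorem}

The main step is a one-sided estimate.

\begin{proposition}\label{onesided}
There are $\alpha\in(0,1/2)$ and $C$, depending only on the data above, such that
\[
\ip{Y-X}{\nu(X)}\le C|Y-X|^{1+\alpha}\qquad\text{for all }X,Y\in M .
\]
\end{proposition}

\begin{proof}
For $0<\eta\le1$ put $Y_\eta=Y-\eta E(Y)$ and $M_\eta=\{Y_\eta:Y\in M\}$. Thus $M_\eta$ is a
downward translate of $M$ in case (G), and is $(1+\eta)M$ in case (S). For $X,Y\in M$ let
\begin{equation}\label{z}
z=Y_\eta-X=(1+\iota\eta)(Y-X)-\eta E(X).
\end{equation}
We have
\begin{equation}\label{sep}
\eta+|Y-X|\le C|z| .
\end{equation}
Indeed, it suffices to bound $\eta$. In case (G) this follows from the Lipschitz bound for
$u$. In case (S), the function that is homogeneous of degree one and equals $1$ on $M$ has
gradient of length $1/v\le1/(2a)$, and it equals $1+\eta$ on $M_\eta$.

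Let $\beta\in[2/3,1)$, to be fixed in Step 4. \emph{Until then all constants are independent
of $\beta$.} Put $g=v-a\ge a$ and
\[
\mu=\frac{2\ip z{\nu(X)}}{|z|^2},\qquad Q(X,Y,\eta)=\frac{\eta^\beta\mu}{g(X)} .
\]
We shall show that $Q_*=\sup Q\le C$. We may assume $Q_*>0$.

Since $M$ is compact and $C^2$, \eqref{z} and \eqref{sep} show that $\mu$ is bounded above by
a constant depending on $M$. So the supremum is attained at some $(X,Y,\eta)$ with $\eta>0$.
We work at this point and write
\[
\nu=\nu(X),\qquad t=\ip z\nu=\tfrac12\mu|z|^2>0 .
\]
As $Q_*\le\mu/a$, we may assume that $\mu$ exceeds any given constant. Since $|z|\le2/\mu$,
both $\eta$ and $|Y-X|$ are then small. In particular $\eta<1$.

Let $\mathcal B$ be the open ball with centre $X+\nu/\mu$ and radius $1/\mu$. Its boundary
contains $X$ and $Y_\eta$. By maximality in $Y$, the ball $\mathcal B$ does not meet $M_\eta$.

Suppose, in case (G), that the projection of $\overline{\mathcal B}$ to $\R^n$ contains a
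point $x_0\in\partial\Omega$. Then the projections $x,y$ of $X,Y$ lie within $2/\mu$ of
$x_0$. They can be joined to $x_0$ in $\overline\Omega$ by paths of length at most $C/\mu$.
From $t>0$ and \eqref{bdry},
\[
\eta<u(y)-u(x)-Du(x)\cdot(y-x)\le C\mu^{-3/2}.
\]
Hence $Q_*\le C\mu^{1-3\beta/2}\le C$. So in case (G) we may assume
$\overline{\mathcal B}\subset\Omega\times\R$. In particular $X$ and $Y$ are interior points.

\smallskip
\emph{Step 1: first order conditions.}
The point $X$ lies strictly above $M_\eta$ in case (G), and strictly inside it in case (S).
So the same holds for $\mathcal B$. Thus the inner normal of $\mathcal B$ at $Y_\eta$ is the
normal of $M_\eta$:
\[
\nu':=\nu(Y)=\nu-\mu z .
\]
Let $A$ be the second fundamental form of $M$ at $X$, and $B$ that of $M_\eta$ at $Y_\eta$.
Then $B\in\Gamma$ and $B\le\mu I$, so $|B|\le n\mu$.

Let $\theta>0$ be the angle between $\nu$ and $\nu'$. Since $|Y-X|$ is small,
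$\ip{E(Y)}\nu\ge0$. Hence $\ip{E(Y)}{\nu+\nu'}\ge2a$, and so $\theta\le\pi-c$. Define unit
vectors $T\in T_XM$ and $T'\in T_YM$ by
\[
\nu'=\cos\theta\,\nu-\sin\theta\,T,\qquad T'=\cos\theta\,T+\sin\theta\,\nu .
\]
Then
\begin{equation}\label{trig}
\mu t=1-\cos\theta,\qquad \mu|z|=2\sin\tfrac\theta2,\qquad
\mu z^\top=\sin\theta\,T,\qquad \mu\ip z{T'}=\sin\theta .
\end{equation}

Consider the function
\[
Z(X,Y,\eta)=\ip z{\nu(X)}-\tfrac12K|z|^2,\qquad K=Q_*\eta^{-\beta}g(X).
\]
It is nonpositive, and at our point $Z=0$ and $K=\mu$. Differentiating in $\eta$ and in $X$
gives
\begin{gather}
\eta\,v(Y)=\beta t,\label{crit-eta}\\
\ip z{\nabla_i\nu}-t\frac{\nabla_ig}g=\ip{\nu'}{e_i},\qquad\text{that is,}\qquad
(\mu-\kappa_i)T_i=\tan\tfrac\theta2\;\frac{\nabla_ig}g .\label{crit-X}
\end{gather}
Since $\nabla_ig=-\kappa_iE_i$, the last identity says that
\begin{equation}\label{xi}
A\xi=\mu T,\qquad\text{where }\ \xi=T-\tan\tfrac\theta2\;\frac{E^\top}g,\quad|\xi|\le C .
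\end{equation}
In particular $\mu|T_i|\le C|\kappa_i|$.

Along any curve of triples $(X,Y,\eta)$ through our point,
\begin{equation}\label{second}
0\ge\ddot Z=\ip{\ddot z}{\nu'}+2\ip{\dot z}{\dot\nu}+\ip z{\ddot\nu}
-\mu|\dot z|^2-2\dot K\ip z{\dot z}-\tfrac12\ddot K|z|^2 .
\end{equation}

\smallskip
\emph{Step 2: varying $X$ and $Y$.}
Fix $\eta$. Move $X$ along a geodesic of $M$ with velocity $e_i$, and move $Y_\eta$ along a
geodesic of $M_\eta$ with velocity $\tau$. Then $\dot z=\tau-e_i$, and \eqref{second} reads
\begin{equation}\label{second-i}
0\ge J_i(\tau)-\kappa_i\cos\theta+\ip z{\nabla_{ii}\nu}-t\frac{\nabla_{ii}g}g,
\end{equation}
where
\[
J_i(\tau)=B(\tau,\tau)-2\kappa_i\ip{\tau-e_i}{e_i}-\mu|\tau-e_i|^2
-2\mu\frac{\nabla_ig}g\ip z{\tau-e_i}.
\]
Let $R_\pm:T_XM\to T_YM$ be the isometries that fix $T_XM\cap T_YM$ and send $T$ to $\pm T'$.
For $\tau=R_\pm e_i$ we have $\tau-e_i=T_i(\pm T'-T)$. Hence
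\[
|\tau-e_i|^2=-2\ip{\tau-e_i}{e_i}=2(1\mp\cos\theta)T_i^2,\qquad
\mu\ip z{\tau-e_i}=-(1\mp1)\sin\theta\,T_i .
\]
Using \eqref{crit-X} and $\sin\theta\cot\frac\theta2=1+\cos\theta$, we obtain
\begin{align*}
J_i(R_\pm e_i)-B(R_\pm e_i,R_\pm e_i)
&=2(\mu-\kappa_i)T_i^2\big[-(1\mp\cos\theta)+(1\mp1)(1+\cos\theta)\big]\\
&=2(\cos\theta\mp1)(\mu-\kappa_i)T_i^2 .
\end{align*}
The factors $\cos\theta-1$ and $\cos\theta+1$ have opposite signs. So, whatever the sign of
$\sum_iF^i(\mu-\kappa_i)T_i^2$, one choice $R\in\{R_+,R_-\}$ satisfies
\begin{equation}\label{choice}
\sum_iF^iJ_i(Re_i)\ge\tr(F\tilde B),\qquad \tilde B=R^{-1}BR\in\Gamma .
\end{equation}

We now perturb this choice. Recall that $|\nabla_ig|\le C|\kappa_i|$, $\mu|z|\le2$,
$\mu|Re_i-e_i|\le C|\kappa_i|$ and $|B|\le n\mu$. So for $w\in T_YM$,
\[
J_i(Re_i+w)\ge J_i(Re_i)+2\ip{BRe_i}w-C|\kappa_i||w|-(n+1)\mu|w|^2 .
\]
Take $w=\delta BRe_i/\mu$ with $0<\delta\le1/(n+1)$, and put $\tau_i=Re_i+w$. Then
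\eqref{choice} gives
\begin{equation}\label{J}
\sum_iF^iJ_i(\tau_i)\ge\tr(F\tilde B)+\frac\delta{2\mu}\tr(F\tilde B^2)
-\frac{C\delta}\mu\cS .
\end{equation}
For the other terms of \eqref{second-i}, we use \eqref{crit-X}, \eqref{Lnu} and \eqref{Lv}:
\begin{equation}\label{other}
\begin{aligned}
\sum_iF^i\Big(\ip z{\nabla_{ii}\nu}-t\frac{\nabla_{ii}g}g\Big)
&=\ip z{L\nu}-t\frac{Lg}g-\ip b{\nu'}\\
&=\frac ag\,t\cS-\ip{\psi_X}{z^\top}-\ip b{\nu'}+O(t).
\end{aligned}
\end{equation}

By \eqref{trig} and \eqref{crit-eta}, we have $\eta\le Ct\le C\theta^2$ and $|z|\le\theta$.
Thus $Y-X=z^\top+t\nu+\eta E(Y)=z^\top+O(\theta^2)$. The equation at $X$ and at $Y$, together
with Taylor's formula, gives
\begin{equation}\label{taylor}
\log\frac{P(\tilde B)}{P(A)}=\psi(Y,\nu')-\psi(X,\nu)-m\log(1+\iota\eta)
=\ip{\psi_X}{z^\top}+\ip b{\nu'}+O(\theta^2).
\end{equation}

Multiply \eqref{second-i}, with $\tau=\tau_i$, by $F^i$ and sum over $i$. Insert \eqref{J},
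\eqref{other} and \eqref{taylor}. Since $\cos\theta\sum F^i\kappa_i\le m$ and
$t\ge c\theta^2/\mu$, we get
\[
\cD(A,\tilde B)+\frac{c\theta^2-C\delta}\mu\,\cS+\frac\delta{2\mu}\tr(F\tilde B^2)
\le C\theta^2 .
\]
Choose $\delta=c'\theta^2$ with $c'>0$ a sufficiently small constant. Then
\begin{equation}\label{comparable}
\cD(A,\tilde B)\le C,\qquad \tr\big(F(A^2+\tilde B^2)\big)\le C\mu .
\end{equation}

\smallskip
\emph{Step 3: varying $Y$ and $\eta$.}
Put $\tau=z+\frac\eta\beta E(Y)$. Since $\ip z{\nu'}=t-\mu|z|^2=-t$, \eqref{crit-eta} shows
that $\tau\in T_YM$. Also $|\tau|\le C|z|$.

Fix $X$. Move $Y$ along a geodesic of $M$ with velocity $\tau/(1+\iota\eta)$, and move $\eta$
linearly with velocity $\eta/\beta$. Then
\[
\dot z=z,\qquad \ip{\ddot z}{\nu'}=B(\tau,\tau),\qquad \dot K=-\mu,\qquad
\ddot K=\frac{1+\beta}\beta\mu .
\]
Here the mixed term $2\iota\dot\eta\dot Y$ in $\ddot z$ is tangent and does not contribute.
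So \eqref{second} gives
\[
B(\tau,\tau)\le2t-4t+\frac{1+\beta}\beta\,t=\frac{1-\beta}\beta\,t .
\]
On the other hand, $\nu=\cos\theta\,\nu'+\sin\theta\,T'$ gives
\[
\sin\theta\,\ip\tau{T'}=\ip\tau\nu=t+\frac\eta\beta\ip{E(Y)}\nu\ge t .
\]
Put $\zeta=R^{-1}\tau/\ip\tau{RT}$, so that $\ip\zeta T=1$. By \eqref{trig} and \eqref{xi},
\begin{equation}\label{flat}
|\zeta|\le\frac{C|z|\sin\theta}t\le C,\qquad A(\xi,\zeta)=\mu,\qquad
\tilde B(\zeta,\zeta)\le\frac{1-\beta}\beta\,\frac{\sin^2\theta}t\le3(1-\beta)\mu .
\end{equation}

\smallskip
\emph{Step 4: conclusion.}
By \eqref{xi}, \eqref{comparable} and \eqref{flat}, the data $A,\tilde B,\xi,\zeta$ satisfy
the displayed hypotheses of Lemma \ref{alg} with a constant $C_1$ independent of $\beta$. Fix
$\beta\in[2/3,1)$ with $3(1-\beta)\le\varepsilon_*$. The lemma and \eqref{flat} then force
$\mu<\mu_*$. This proves $Q_*\le C$.

Now let $X,Y\in M$ be arbitrary and put $t_0=\ip{Y-X}{\nu(X)}$. We may assume
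$0<t_0\le2a$, since otherwise the assertion is trivial. Take $\eta=t_0/(2v(X))$. By
\eqref{z}, $\ip z{\nu(X)}\ge t_0/2$ and $|z|\le C|Y-X|$. So $Q\le C$ gives
$t_0^{1+\beta}\le C|Y-X|^2$. This is the assertion, with $\alpha=(1-\beta)/(1+\beta)$.
\end{proof}

\begin{proposition}\label{holder}
$|\nu(X)-\nu(Y)|\le C|X-Y|^\alpha$ for all $X,Y\in M$.
\end{proposition}

\begin{proof}
In case (S), near each of its points $M$ is a graph of bounded slope over a ball of uniform
radius. So in both cases it suffices to bound $|Du(x)-Du(y)|$ for a graph function $u$ and
small $r=|x-y|$. We may assume that $u$ is defined on $B_{8r}(x)$, since otherwise
\eqref{bdry} applies.

Let $\ell_x,\ell_y$ be the tangent affine functions of $u$ at $x$ and $y$. By Proposition
\ref{onesided},
\[
u\le\min(\ell_x,\ell_y)+C'r^{1+\alpha}\quad\text{on }B_{8r}(x).
\]
Thus $U=\ell_x-u+C'r^{1+\alpha}$ is nonnegative, and $U(x)=C'r^{1+\alpha}$. As the mean
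curvature is positive, $U$ is a supersolution of the uniformly elliptic operator
$\sum(\delta_{ij}-u_iu_j/(1+|Du|^2))D_{ij}$. The weak Harnack inequality
\cite[Theorem 9.22]{GT} gives a uniform $\epsilon>0$ with
\[
\Big(r^{-n}\int_{B_{4r}(x)}U^\epsilon\Big)^{1/\epsilon}\le C\inf_{B_{4r}(x)}U
\le Cr^{1+\alpha}.
\]
Let $e$ be the unit vector in the direction of $Du(x)-Du(y)$. We have $U\ge\ell_x-\ell_y$ and
$(\ell_x-\ell_y)(y)\ge-C'r^{1+\alpha}$. Therefore
\[
U\ge\tfrac r2|Du(x)-Du(y)|-C'r^{1+\alpha}\quad\text{on }B_{r/2}(y+re)\subset B_{4r}(x).
\]
It follows that $|Du(x)-Du(y)|\le Cr^\alpha$.
\end{proof}

\section{The curvature estimate}

\begin{proof}[Proof of Theorem \ref{global}]
Let $N\ge4$, to be chosen below. Constants $C_N$ may depend on $N$. By Proposition
\ref{holder}, we may extend $\nu$ to a H\"older map on $\R^{n+1}$ and mollify it. This gives a
smooth vector field $V$ with $|\nu-V|\le1/N$ on $M$ and $\|V\|_{C^2}\le C_N$. By \eqref{Lnu},
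\[
L\big(\tfrac12|\nu-V|^2\big)=\sum_iF^i|\kappa_ie_i+D_{e_i}V|^2+\ip{\nu-V}{L\nu-LV}
\ge\tfrac14\cS-C_N\cT ,
\]
and $L(\frac12|X|^2)\ge\cT-C$. So for a suitable $N'=N'(N)$, the function
$\phi=\frac N2|\nu-V|^2+\frac{N'}2|X|^2$ satisfies
\begin{equation}\label{phi}
|\phi|\le C_N,\qquad L\phi\ge\tfrac N4\cS-C_N,\qquad|\nabla_i\phi|\le|\kappa_i|+C_N .
\end{equation}
The coefficient of $|\kappa_i|$ here does not grow with $N$. This is what the H\"older
estimate provides.

Maximize $\log\kappa_1+\phi$ over $M$. By \eqref{bdry} we may assume that the maximum is
interior and that $\kappa_1\ge1$ there. Extend $e_1$ by parallel transport along radial
geodesics. Then $\log h_{11}+\phi$ has a local maximum at the same point, so
$h_{11i}/\kappa_1=-\nabla_i\phi$.

We have $h_{11ii}=h_{ii11}+\kappa_1^2\kappa_i-\kappa_1\kappa_i^2$. Concavity, the Codazzi
equations and the formula for second derivatives of a function of the eigenvalues
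\cite{Ba} give
\[
-D^2(\log P)(\nabla_1h,\nabla_1h)\ge
2\sum_{\kappa_i<\kappa_1}\frac{F^i-F^1}{\kappa_1-\kappa_i}h_{11i}^2 .
\]
Also $\nabla_{11}[\psi(X,\nu)]\ge-\sum_ib_ih_{11i}-C_2\kappa_1^2$, with $C_2$ independent of
$N$. Differentiating the equation twice, we therefore obtain
\begin{equation}\label{Llog}
L\log h_{11}\ge-\cS-C_2\kappa_1
+\frac2{\kappa_1}\sum_{\kappa_i<\kappa_1}\frac{F^i-F^1}{\kappa_1-\kappa_i}h_{11i}^2
-\sum_iF^i\frac{h_{11i}^2}{\kappa_1^2}.
\end{equation}

We split the indices as in \cite{CW,SUW}. If $\kappa_i\ge-\kappa_1/3$ and $F^i\ge3F^1$, the
$i$th term of the first sum absorbs the $i$th term of the second. Every other index has
$F^i\le9\cS/\kappa_1^2$. By \eqref{phi}, these other indices contribute at most
$(2+C_N\kappa_1^{-2})\cS$ to the second sum. Hence
\[
0\ge\Big(\frac N4-3-\frac{C_N}{\kappa_1^2}\Big)\cS-C_2\kappa_1-C_N .
\]
Take $N=4(nC_2+5)$ and use $\kappa_1\le n\cS$. Then either $\kappa_1^2\le C_N$ or
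$\cS\le C_N$. In both cases $\kappa_1$ is bounded at the maximum point, and hence everywhere.
By \eqref{Slower}, so is $|\kappa|$.
\end{proof}

\section{Height and gradient estimates}

From now on the hypotheses of Theorem \ref{A} hold, and $u\in C^\infty(\overline\Omega)$ is an
admissible solution with graph $M$. Constants depend on $P,\Omega,\varphi,\uu$, and on
$\inf f$ and $\|f\|_{C^2}$ over the range of heights found below.

We need two further properties of the operator. Versions of them appear in \cite{Iv,D2}.

\begin{lemma}\label{special}
Let $P=\cM_p$ or $\sigma_k$, and let $\kappa\in\Gamma$. Put
$\cS_r=\sum_{i\ne r}F^i\kappa_i^2$. For each index $r$, with constants depending only on $n$:
\begin{enumerate}
\item if $\kappa_r<0$, then $F^r\ge c\cT$;
\item either $F^r|\kappa_r|\le C$ or $F^r\kappa_r^2\le C\cS_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\kappa_r\le0$, then \eqref{basic} gives
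$F^r|\kappa_r|\le\sum_{\kappa_i>0}F^i\kappa_i\le(nF^r\cS_r)^{1/2}$. So in (2) we may assume
$\kappa_r>0$.

Let $P=\cM_p$, so that $F^r=\sum_{I\ni r}1/\kappa_I$. A negative $\kappa_r$ is among the $p$
smallest entries. Hence $F^r\ge1/\min_I\kappa_I\ge\cT/(pm)$, which is (1). For (2), if
$\kappa_n\ge-\kappa_r/(2n)$, then $\kappa_I\ge\kappa_r/2$ for all $I\ni r$, so
$F^r\kappa_r\le2m$. Otherwise $r\ne n$ and $F^r\kappa_r^2\le4n^2F^n\kappa_n^2\le4n^2\cS_r$.

Let $P=\sigma_k$. Since $\sigma_1=\cM_n$ and $\sigma_n=\cM_1$, assume $2\le k\le n-1$. Let
$\varsigma_j$ be the $j$th elementary symmetric function of $(\kappa_i)_{i\ne r}$. It is
positive for $j\le k-1$, and $F^r=\varsigma_{k-1}/\sigma_k$. If $\kappa_r<0$, then
\[
\varsigma_{k-1}=\sigma_{k-1}-\kappa_r\varsigma_{k-2}\ge\sigma_{k-1}
=\frac{\sigma_k\cT}{n-k+1},
\]
which is (1).

For (2), suppose $F^r\kappa_r>2$. Since $\sigma_k=\kappa_r\varsigma_{k-1}+\varsigma_k>0$, we
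have $\frac12\kappa_r\varsigma_{k-1}<-\varsigma_k<\kappa_r\varsigma_{k-1}$. Newton's
inequality in $n-1$ variables then gives
\[
(k+1)\varsigma_{k+1}\le k\,\frac{n-k-1}{n-k}\,\frac{\varsigma_k^2}{\varsigma_{k-1}}
\le k\,\frac{n-k-1}{n-k}\,\kappa_r|\varsigma_k| .
\]
Apply the identity
$\sum_i\lambda_i^2\,\partial_i\sigma_j=\sigma_1\sigma_j-(j+1)\sigma_{j+1}$ to
$\lambda=(\kappa_i)_{i\ne r}$, with $j=k-1$ and $j=k$. We find
\[
\sigma_k\cS_r=\varsigma_1\sigma_k-k\kappa_r\varsigma_k-(k+1)\varsigma_{k+1}
\ge\frac k{n-k}\kappa_r|\varsigma_k|\ge\frac k{2(n-k)}\sigma_kF^r\kappa_r^2 .\qedhere
\]
\end{proof}

\begin{proposition}\label{C1}
We have $u\ge\uu$ and $\|u\|_{C^1}\le C$. The admissible solution is unique.
\end{proposition}

\begin{proof}
\emph{Comparison.} Suppose $\uu-u$ has a positive maximum. At a maximum point the gradients
agree. Since $\Gamma$ is open and convex, all convex combinations of $u$ and $\uu$ are
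admissible near that point. As $f$ is nondecreasing in $x_{n+1}$, the function $\uu-u$ is
there a subsolution of a linear elliptic equation without zero order term. By the strong
maximum principle, the set of maximum points is open. It is also closed, which contradicts the
boundary condition.

So $u\ge\uu$, and the same argument gives uniqueness. Since $\tr h>0$, also
$u\le\max\varphi$.

\emph{Boundary gradient.} The function $\uu$ is a lower barrier. Let $d$ be the distance to
$\partial\Omega$. On $\{0\le d\le\delta\}$ put
\[
\bar u=\varphi+\chi(d),\qquad \chi(d)=N^{-1}\log(1+\ell d),\qquad \ell\delta\ge1 .
\]
Then $\chi''=-N\chi'^2$ and $\chi'\ge1/(2N\delta)$.

At a point of this strip, let $\xi_1,\dots,\xi_{p-1}$ be orthonormal principal directions for
the $p-1$ largest curvatures $\kappa_j^b$ at the nearest boundary point. Let $\xi_p=\ev$.
Regarding $d$ as a function on $\R^{n+1}$, we get from \eqref{Bp} that
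\[
\sum_{j\le p}D^2d(\xi_j,\xi_j)=-\sum_{j<p}\frac{\kappa_j^b}{1-d\kappa_j^b}
\le-\sum_{j<p}\kappa_j^b\le0 .
\]
The vectors
\[
\xi_j+\epsilon_jDd,\qquad \epsilon_j=\frac{\ip{\ev-D\varphi}{\xi_j}}{\chi'+\ip{D\varphi}{Dd}},
\]
span a $p$-plane $\Pi$ tangent to the graph of $\bar u$. Their Gram matrix is
$\delta_{jl}+\epsilon_j\epsilon_l$. When $\chi'$ is large,
$1/(2\chi')\le|\epsilon|\le C/\chi'\le1$. Since $D^2d\,Dd=0$,
\[
\tr_\Pi D^2\bar u=\chi'\sum_{j\le p}D^2d(\xi_j,\xi_j)
+\chi''\frac{|\epsilon|^2}{1+|\epsilon|^2}+O(1)\le-\frac N8+C .
\]

Choose $N>8C$. Then choose $\delta$ so small that $\chi'$ is large, and $\ell$ so large that
$\chi(\delta)\ge2\max|\varphi|$. The second fundamental form of the graph of $\bar u$ has
negative trace on $\Pi$, so $\kappa[\bar u]\notin\cP_p$ throughout the strip. But at an
interior maximum of $u-\bar u$ we would have $\kappa[\bar u]\in\Gamma\subset\cP_p$. Thus
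$u\le\bar u$ in the strip, and $|Du|\le C$ on $\partial\Omega$.

\emph{Global gradient.} Following \cite{CNS,D2}, consider an interior maximum of
$-\log v+Nx_{n+1}$ on $M$, with a new constant $N$. There
$-\kappa_iE_i=\nabla_iv=NvE_i$. So $\kappa_i<0$ whenever $E_i\ne0$, and then $F^i\ge c$ by
Lemma \ref{special}(1). Moreover
$\ip{\psi_X^\top}\ev=\partial_{n+1}\psi-v\ip{\psi_X}\nu\ge-Cv$. By \eqref{Lnu} and \eqref{Lv},
\[
0\ge N^2\sum_iF^iE_i^2-C-CN\ge cN^2(1-v^2)-C-CN .
\]
For large $N$ this gives $v^2\ge1/2$ at the maximum point. Together with the boundary
estimate, we get $v\ge c$ on $M$.
\end{proof}

\section{Boundary estimates}

We now prove \eqref{bdry}. Let $\Gamma'$ be the set of symmetric $(n-1)\times(n-1)$ matrices
$H$ such that $H\oplus R\in\Gamma$ for some $R\in\R$. It is an open convex cone, invariant
under orthogonal conjugation, and it contains the positive definite matrices.

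The restriction of any $A\in\Gamma$ to a hyperplane lies in $\Gamma'$. To see this, average
$A$ with its conjugate under the reflection in that hyperplane. Moreover,
\begin{equation}\label{growth}
H\oplus R\in\Gamma\ \text{ for large $R$},\qquad P(H\oplus R)\to\infty\ \text{ as }R\to\infty,
\end{equation}
uniformly for $H$ in compact subsets of $\Gamma'$. Indeed, $P(H\oplus R)$ is a polynomial in
$R$, and it is strictly increasing once $H\oplus R\in\Gamma$. Uniformity follows from
monotonicity and compactness.

\begin{lemma}\label{barrier}
Let $x_0\in\partial\Omega$ and $r_0,\Lambda>0$. Let $U$ be a $C^2$ function on
$M\cap\{|x-x_0|\le r_0\}$ such that
\[
U\le\Lambda,\qquad LU\ge-\Lambda(\cT+|\nabla U|),\qquad
U\le\Lambda|x-x_0|^2\ \text{ on }\partial M .
\]
Then $U\le C|x-x_0|$, where $C$ depends also on $r_0$ and $\Lambda$.
\end{lemma}

\begin{proof}
Let $X_0=(x_0,\varphi(x_0))$ and $\rho(X)=\uu(x)-x_{n+1}$. On $M$ we have
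$-C|x-x_0|\le\rho\le0$. Consider the function of $n+1$ variables
\[
\Psi=\rho-\epsilon d+\tfrac K2(\rho^2+d^2)-\epsilon|x-x_0|^2 .
\]
Let $H$ be the restriction of $D^2\rho(X_0)$ to $T_{X_0}\partial M$. It is $|D\rho|$ times the
restriction of the second fundamental form of the graph of $\uu$. So we can fix
$\epsilon_1>0$ such that $H-4\epsilon_1I$ stays in a compact subset of $\Gamma'$ as $x_0$
varies. Fix $\epsilon>0$ with $\epsilon|D^2(d+|x-x_0|^2)|\le\epsilon_1$ near $\partial\Omega$.

The vectors $D\rho$ and $Dd$ at $X_0$ are uniformly independent, and they span
$(T_{X_0}\partial M)^\perp$. Given $R$, we can therefore choose $K$ such that at $X_0$
\[
D^2\rho+K(D\rho\otimes D\rho+Dd\otimes Dd)\ge(H-\epsilon_1I)\oplus(R+3\epsilon_1)I_2 .
\]
By uniform continuity we can then choose $\delta\le r_0$ such that, on
$M_\delta=M\cap\{|x-x_0|\le\delta\}$,
\begin{gather*}
D^2\Psi\ge H_R+\epsilon_1I,\qquad\text{where } H_R=(H-4\epsilon_1I)\oplus RI_2,\\
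|D\Psi|\le C_3,\qquad -C_3|x-x_0|\le\Psi\le-\epsilon|x-x_0|^2 .
\end{gather*}
Here $C_3$ is independent of $R$.

Let $R$ be large. By Cauchy's interlacing theorem, the ordered eigenvalues of the restriction
of $H_R$ to \emph{any} hyperplane are at least those of $(H-4\epsilon_1I)\oplus R$. Apply this
to $T_XM$. By \eqref{basic} and \eqref{Lnu},
\[
L\Psi\ge\epsilon_1\cT+c\,P\big((H-4\epsilon_1I)\oplus R\big)^{1/m}-CC_3 .
\]
By \eqref{growth} we may fix $R$ so that $L\Psi\ge\epsilon_1\cT+\Lambda|\nabla\Psi|$ on
$M_\delta$.

Take $N>\Lambda/\epsilon_1$ so large that $U+N\Psi\le0$ on $\partial M_\delta$. At an interior
maximum of $U+N\Psi$ we would have $|\nabla U|=N|\nabla\Psi|$, and hence
$L(U+N\Psi)\ge(N\epsilon_1-\Lambda)\cT>0$. This is impossible. So
$U\le-N\Psi\le C|x-x_0|$ on $M_\delta$. Outside $M_\delta$ the bound follows from
$U\le\Lambda$.
\end{proof}

\begin{proposition}\label{C2b}
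The bounds \eqref{bdry} hold with a constant $C_0$ depending only on the data.
\end{proposition}

\begin{proof}
Regard $q=Du$ as a map on $M$. For $V\in\R^n$ let $\hat V=(V,q\cdot V)\in TM$ be its lift. Put
\[
\tilde L=L+\frac2v\sum_iF^i\nabla_iv\,\nabla_i .
\]
For constant $V$ we have $q\cdot V=-\ip\nu{(V,0)}/v$. So \eqref{Lnu} gives
\begin{equation}\label{q}
\tilde Lq=O(1),\qquad \nabla_iq\cdot V=\frac{\kappa_i}v\ip{e_i}{\hat V}.
\end{equation}
In particular $c|\kappa_i|\le|\nabla_iq|\le C|\kappa_i|$. For any function $W$ on $M$,
\begin{equation}\label{LLtilde}
|LW-\tilde LW|\le C\sum_iF^i|\kappa_i||\nabla_iW| .
\end{equation}

Near a point $x_0\in\partial\Omega$, choose smooth independent vector fields
$V_1,\dots,V_{n-1}$ that are tangent to $\partial\Omega$ and whose lifts
$(V_j,D\varphi\cdot V_j)$ are orthonormal along $\partial M$. They can be chosen with uniform
bounds on a neighbourhood of uniform size. Let $\gamma=Dd$ be the inner normal.

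\smallskip
\emph{Step 1: tangential and mixed derivatives.}
The functions $W_j=D(u-\varphi)\cdot V_j$ vanish on $\partial M$. By \eqref{q},
\[
\nabla_iW_j=\frac{\kappa_i}v\ip{e_i}{\hat V_j}+O(1),\qquad
|\tilde LW_j|\le C\Big(\cT+\sum_iF^i|\kappa_i|\Big).
\]
At a given point let $w\in TM$ be a unit vector orthogonal to all $\hat V_j$. Let $r$ be an
index for which $w_r^2$ is largest. For $i\ne r$ we have
$\sum_j\ip{e_i}{\hat V_j}^2\ge c(1-w_i^2)\ge c/2$. Using also $\sum F^i\kappa_i=m$, we get
\[
\sum_{i,j}F^i(\nabla_iW_j)^2\ge c\cS_r-C\cT,\qquad
\sum_iF^i|\kappa_i|\le m+2\sum_{i\ne r}F^i|\kappa_i|\le m+2(\cT\cS_r)^{1/2}.
\]

Following Ivochkina, let $W=\pm W_l+\sum_jW_j^2$. The last estimates give
$\tilde LW\ge c\cS_r-C\cT$. In \eqref{LLtilde}, apply the Cauchy--Schwarz inequality to the
terms with $i\ne r$. By Lemma \ref{special}(2), the term with $i=r$ either is at most
$C|\nabla W|$ or can be treated in the same way. Hence
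\[
LW\ge-C\Big(\cT+|\nabla W|+\sum_iF^i(\nabla_iW)^2\Big).
\]
For large $N$, Lemma \ref{barrier} applies to $U=e^{NW}-1$. It gives $|W_l|\le C|x-x_0|$, and
therefore
\begin{equation}\label{mixed}
|D^2u(x_0)V_l|\le C\qquad(1\le l\le n-1).
\end{equation}
As $x_0$ is arbitrary, $Du|_{\partial\Omega}$ is uniformly Lipschitz.

\smallskip
\emph{Step 2: the H\"older bound.}
Let $\Theta=|q-Du(x_0)|^2$. By \eqref{q}, $\tilde L\Theta\ge c\cS-C$. By \eqref{LLtilde},
\[
L\Theta\ge c\cS-C-C\sum_iF^i(\nabla_i\Theta)^2 .
\]
So for large $N$ the function $\Xi=e^{N\Theta}-1$ satisfies
\begin{equation}\label{Xi}
L\Xi\ge c\cS-C,\qquad \Xi\ge0,\qquad \Xi\le C|x-x_0|^2\ \text{ on }\partial M .
\end{equation}
The last bound comes from Step 1. Lemma \ref{barrier} gives $\Theta\le C|x-x_0|$, which is the
second bound in \eqref{bdry}.

\smallskip
\emph{Step 3: the double normal derivative.}
We use the method of \cite{T}. On $\partial\Omega$ let $H(x)=(D^2u(V_j,V_l))$. This is
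$v^{-1}$ times the restriction of $h$ to $T\partial M$. So it lies in $\Gamma'$, and it is
bounded by \eqref{mixed}. Define $\underline H$ and $H^\varphi$ in the same way from $\uu$ and
$\varphi$. If $\mathrm{II}$ is the matrix of the second fundamental form of $\partial\Omega$
in the frame $V_j$, then
\begin{equation}\label{H}
H=H^\varphi-\partial_\gamma(u-\varphi)\,\mathrm{II}
=\underline H-\partial_\gamma(u-\uu)\,\mathrm{II}.
\end{equation}

We claim that $H(x)$ stays in a fixed compact subset of $\Gamma'$. This is clear if $\Gamma'$
is the whole space. Otherwise let $\mathcal G$ be the set of symmetric matrices $G$ with
$\tr G=1$ and $\tr(GH')\ge0$ for all $H'\in\Gamma'$. It is nonempty and compact. The function
$\Phi(H')=\min_{G\in\mathcal G}\tr(GH')$ is orthogonally invariant, and
$\Gamma'=\{\Phi>0\}$. So it suffices to bound $\Phi_0=\min_{\partial\Omega}\Phi(H)$ from below
by a positive constant.

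Let this minimum be attained at $x_0$, with $\Phi_0=\tr(GH(x_0))$ and $G\in\mathcal G$. Put
$c_1=\min_{\partial\Omega}\Phi(\underline H)>0$. We may assume $\Phi_0\le c_1/2$. Since
$0\le\partial_\gamma(u-\uu)\le C$, \eqref{H} shows that $\tr(G\,\mathrm{II})\ge c$ at $x_0$.

Extend $\mathrm{II}$ and $H^\varphi$ smoothly near $x_0$, and put
\[
\omega=\tr(G\,\mathrm{II})\,\partial_\gamma(u-\varphi)-\tr(GH^\varphi)+\Phi_0 .
\]
On the boundary $\omega=\Phi_0-\tr(GH)\le0$, with equality at $x_0$. Since $\omega$ is a smooth
function of $(x,q)$ with uniform bounds, \eqref{q} and \eqref{LLtilde} give
$|L\omega|\le C(\cS+\cT)$. By \eqref{Xi}, Lemma \ref{barrier} applies to $\omega+N'\Xi$ for
large $N'$. Hence $\omega\le C|x-x_0|$, which gives $u_{\gamma\gamma}(x_0)\le C$.

Together with \eqref{mixed} and $\tr h>0$, this bounds $h$ at $x_0$. As $P(h)\ge\inf f$, the
matrix $h$ at $x_0$ lies in a fixed compact subset of $\Gamma$. So $H(x_0)$ lies in a fixed
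compact subset of $\Gamma'$, and $\Phi_0\ge c$. This proves the claim.

Finally, at any boundary point, complete the $\hat V_j$ to an orthonormal basis of $TM$. By
\eqref{mixed}, all entries of $h$ except $h_{nn}$ are bounded. For a small uniform
$\epsilon>0$, the matrix $vH-\epsilon I$ stays in a compact subset of $\Gamma'$, and
\[
h\ge(vH-\epsilon I)\oplus(h_{nn}-C/\epsilon).
\]
By \eqref{growth} and the equation, $h_{nn}\le C$. The lower bound follows from $\tr h>0$.
\end{proof}

\section{Existence}

\begin{proof}[Proof of Theorem \ref{A}]
Uniqueness is part of Proposition \ref{C1}. Propositions \ref{C1} and \ref{C2b} and Theorem
\ref{global} give $\|u\|_{C^2(\overline\Omega)}\le C$ for every smooth admissible solution. So
$\kappa$ stays in a compact subset of $\Gamma$. The equation $\log P(\kappa)=\psi$ is then
uniformly elliptic, and it is concave in $D^2u$. The Evans--Krylov estimates up to the
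boundary and the Schauder estimates \cite[Chapters 6 and 17]{GT} bound all higher derivatives.

The linearized operator has zero order coefficient $-\partial_{n+1}\psi\le0$, so it is
invertible under Dirichlet conditions. The continuity method therefore applies along any
smooth path of positive right-hand sides that are nondecreasing in $x_{n+1}$ and have a common
admissible subsolution.

Note that $\uu$ is admissible up to the boundary, since $P(\kappa[\uu])\ge f>0$. We can
approximate $\uu$ in $C^2(\overline\Omega)$ by smooth functions equal to $\varphi$ on
$\partial\Omega$. To do so, take any smooth approximation and subtract its boundary error,
extended constantly along normals and multiplied by a fixed cutoff. This gives a smooth
admissible $u_0$ with boundary values $\varphi$ and
\[
f_0(x):=P(\kappa[u_0])\ge\tfrac12f(x,u_0,\nu[u_0]).
\]
First use the path $(1-s)f_0+\frac s2f$, $0\le s\le1$. The function $u_0$ is a solution at
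$s=0$ and a subsolution throughout. Then use the path $sf$, $\frac12\le s\le1$, with the
subsolution $\uu$. At its end we obtain the required solution.
\end{proof}

\begin{example}\label{ex}
For $P=\cM_p$ with $2\le p\le n$, Theorem \ref{A} fails if \eqref{Bp} is omitted. Let
$\Omega=\{1<|x|<2\}$ and $\varphi=\uu=N(|x|^2-1)$ with $N\ge1$. The graph of $\uu$ is convex,
and $n-1$ of its curvatures exceed $1/4$. So $\uu$ is a subsolution for every constant
$f=\epsilon\le4^{-m}$.

A solution would be radial, because the uniqueness proof does not use \eqref{Bp}. With
$r=|x|$ and $y=u'/\sqrt{1+u'^2}$, the equation reads
\[
\Big(\frac{py}r\Big)^{\binom{n-1}p}\Big(y'+\frac{(p-1)y}r\Big)^{\binom{n-1}{p-1}}=\epsilon .
\]
For small $\epsilon=\epsilon(n,p)$ this forces $y'\le-1/8$ wherever $y\ge1/2$. Hence
$y\le1-(r-1)/8$ on $[1,2]$. It follows that
\[
3N=u(2)-u(1)=\int_1^2\frac{y\,dr}{\sqrt{1-y^2}}\le\int_1^2\sqrt{\frac8{r-1}}\,dr=4\sqrt2 ,
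\]
which is false for $N\ge2$.
\end{example}

\end{document}
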